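\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Asymptotic uniqueness of the pluriclosed flow]{On the asymptotic uniqueness of the pluriclosed flow and its behavior on solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E30, 53C55, 22E25}

\begin{document}
\begin{abstract}
We show that the long-time behavior of the pluriclosed flow is governed by the Aeppli class of the initial metric. If the solutions starting in a class are immortal, then the curvature scales of any two of them differ by a bounded amount. If one of them is of Type III, then so are all the others, and they approach each other at the rate $t^{-1/2}$. No symmetry or non-collapsing assumption is needed. We deduce that, on every complex infra-solvmanifold modelled on a completely solvable group, the flow starting from an arbitrary pluriclosed metric is of Type III and asymptotic to a left-invariant solution, and that its blow-downs on the universal covering subconverge to expanding solitons.
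\end{abstract}
\maketitle

\section{Introduction}

A Hermitian metric $g$ on a compact complex manifold $M$ is \emph{pluriclosed} if its fundamental form $\omega$ satisfies $\partial\bar\partial\omega=0$. Such a metric defines an Aeppli class $[\omega]_A$, its class modulo forms $\bar\partial\beta+\partial\bar\beta$. The \emph{pluriclosed flow} of Streets and Tian \cite{ST10} is the equation
$$
\partial_t\omega_t=-\rho_B^{1,1}(\omega_t)\,,
$$
where $\rho_B$ is the Bismut-Ricci form. It extends the K\"ahler-Ricci flow, and it is expected to geometrize non-K\"ahler manifolds \cite{S20}. The basic test cases are solvmanifolds, such as nilmanifolds, Inoue surfaces and Oeljeklaus-Toma manifolds. On these the flow collapses.

\medskip
Much is known about left-invariant solutions \cite{AL,Bol,FLS1}. Fusi and Vezzoni \cite{FV} proved that on an Oeljeklaus-Toma manifold they collapse to a torus after normalization, and converge to a soliton on the universal covering. Fusi, Lafuente and Stanfield \cite{FLS2} obtained subconvergence to solitons on a class of groups containing the completely solvable ones.

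For non-invariant initial data the literature mostly concerns long-time existence. Streets and Wang \cite{SW} established it on Oeljeklaus-Toma manifolds, and conjectured that the conclusions of \cite{FV} hold for every initial metric. Fusi, Stanfield and Vezzoni \cite{FSV} established it on nilmanifolds, on almost-abelian solvmanifolds and on some further fibrations; see also \cite{GJS}. On K\"ahler manifolds, Streets \cite{S26} determined the maximal existence time and proved convergence when $c_1<0$ or $c_1=0$. For the K\"ahler-Ricci flow, the singularity type at infinity is independent of the initial metric by work of Y. Zhang \cite{YZ} and Wondo and Z. Zhang \cite{WZ}. Their proofs rely on a scalar potential, which pluriclosed metrics do not have.

\medskip
Our first theorem compares two solutions on a general compact complex manifold.

\begin{theorem}\label{mainA}
Let $\omega,\tilde\omega$ be pluriclosed metrics in the same Aeppli class on a compact complex $n$-manifold $M$, and suppose that the solution $\tilde\omega_t$ starting from $\tilde\omega$ is immortal. Assume one of the following:
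\begin{enumerate}
\item[(a)] the solutions starting from $(1-s)\tilde\omega+s\omega$, $s\in[0,1]$, are immortal;
\item[(b)] $M$ admits a K\"ahler metric;
\item[(c)] the universal covering of $M$ has coordinates of exponential growth.
\end{enumerate}
Then the solution $\omega_t$ starting from $\omega$ is immortal. The curvature scales $r(t),\tilde r(t)$ of the two solutions satisfy
$$
|r(t)-\tilde r(t)|\le C\ell\quad\mbox{for all }t>0\,,
$$
and, whenever $\tilde r(t)\ge 2C\ell$,
$$
|\tilde\nabla^k(\omega_t-\tilde\omega_t)|_{\tilde g_t}\le C_k\,\ell\,\tilde r(t)^{-k-1}\,,\qquad k\geq0\,.
$$
Here $\tilde\nabla$ is the Chern connection of $\tilde g_t$, $C$ depends only on $n$, $C_k$ only on $n$ and $k$, and $\ell$ is the constant \eqref{ell}, which depends only on the initial metrics. In particular, if $\tilde\omega_t$ is of Type III, then so is $\omega_t$, and
\begin{equation}\label{rate}
\sup_M|\tilde\nabla^k(\omega_t-\tilde\omega_t)|_{\tilde g_t}=O(t^{-(k+1)/2})\,,\qquad k\geq0\,.
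\end{equation}
\end{theorem}

We explain the terms. Let $\Omega$ and $T$ be the Chern curvature and torsion, and let $\Theta=(|\Omega|^2+|\nabla T|^2+|T|^4)^{1/2}$. An immortal solution is of \emph{Type III} if $t\Theta$ is bounded; this also bounds $t|\Rm|$. The \emph{curvature scale} is
$$
r(t)=\min\Big\{\sqrt t\,,\ \inf_{x\in M,\ \tau\le t}\big(\Theta(x,\tau)^{-1/2}+\sqrt{t-\tau}\,\big)\Big\}\,.
$$
Type III is equivalent to $r(t)\ge c\sqrt t$ for some $c>0$. Condition (c) means that every point of the universal covering has local coordinates which are restrictions of global holomorphic functions of at most exponential growth. Condition (a) is automatic if the maximal existence conjecture of \cite{ST13} holds.

\medskip
Theorem \ref{mainA} reduces the study of a whole Aeppli class to that of a single solution. On solvmanifolds it shows that the left-invariant theory describes the flow of general metrics.

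\begin{theorem}\label{mainB}
Let $M=\Gamma\backslash G$ be a complex infra-solvmanifold and let $\omega$ be a pluriclosed metric on $M$.
\begin{enumerate}
\item[1.] If $[\omega]_A$ contains a left-invariant metric $\tilde\omega$, then $\omega_t$ is immortal, of Type III, and satisfies \eqref{rate}.
\item[2.] If $G$ is completely solvable, then $[\omega]_A$ always contains a left-invariant metric, namely the symmetrization of $\omega$. Moreover, for any $t_j\to\infty$ and any base points, the lifts of $\omega_{t_j}/t_j$ to $G$ subconverge in the Cheeger-Gromov sense to a homogeneous expanding pluriclosed soliton.
\end{enumerate}
\end{theorem}

Infra-solvmanifolds are defined in Section \ref{sec2}, where a compact isotropy group is allowed. Because of this, part 2 covers all nilmanifolds, Inoue and Kodaira surfaces, and Oeljeklaus-Toma manifolds. In particular it contains the conjecture of \cite{SW}. Two questions are not settled here: whether (a) always holds, and what happens in classes without invariant metrics when $G$ is not completely solvable.

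\medskip
The proofs rest on one observation: within an Aeppli class, the linearized flow is a heat equation on $(1,0)$-forms which does not increase their supremum norm. The equation and its Bochner formula are known. They describe the non-K\"ahler part of the potential over a K\"ahler background; see \cite{S16}, \cite[Lemma 6.2]{AFSU} and \cite[Section 2]{S26}. Here we use the equation as a linearization, where it has no source term on any manifold. We integrate it along a path of initial data, first to compare curvature scales (Section \ref{sec3}) and then to compare heat semigroups (Section \ref{sec4}). Section \ref{sec5} studies left-invariant solutions. In Section \ref{sec6} their collapse is used to show that Aeppli classes are invariant. Section \ref{sec7} contains two applications.

\section{Definition of infra-solvmanifolds and preliminaries on the flow}\label{sec2}

Let $G$ be a simply connected solvable Lie group with Lie algebra $\g$ and a left-invariant complex structure $J$. Let $K$ be a compact group of automorphisms of $G$ preserving $J$. Then $L=G\ltimes K$ acts holomorphically on $G$. If $\Gamma\subset L$ is a discrete cocompact subgroup acting freely on $G$, we call $M=\Gamma\backslash G$ a \emph{complex infra-solvmanifold}. Shrinking $K$, we assume that $\Gamma$ projects densely into $K$.

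The groups $L$ and $G$ are unimodular. A tensor on $M$ is \emph{left-invariant} if its lift to $G$ is. The group $G$ is \emph{completely solvable} if every $\ad X$, $X\in\g$, has real eigenvalues. Inoue and Kodaira surfaces are quotients of such groups \cite{Wall}; for Oeljeklaus-Toma manifolds see Section \ref{sec7}.

The compact manifold $Y=\Gamma\backslash L$ has an $L$-invariant probability measure, and its continuous $G$-invariant functions are constant. We identify a form $\varphi$ on $M$ with the $K$-equivariant map
$$
Y\to\Lambda^*\g^*_\C\,,\qquad \Gamma h\mapsto (h^*\varphi)_e\,.
$$
Under this identification $d=\sum e^i\wedge e_i+d_\g$. Here $\{e_i\}$ is a basis of $\g$ acting by vector fields on $Y$, and $d_\g$ is the Chevalley-Eilenberg differential. The mean of $\varphi$ over $Y$ is its \emph{symmetrization} (cf.\ \cite{FG}). Symmetrization is a projection onto left-invariant forms which commutes with $\partial$ and $\bar\partial$ and preserves positivity.

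\medskip
Now let $M$ be any compact complex manifold. We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and $T_{ik\bar p}=\partial_ig_{k\bar p}-\partial_kg_{i\bar p}$. The Chern connection is $\nabla=\nabla'+\nabla''$, and $\Box=\partial_t-g^{k\bar l}\partial_k\partial_{\bar l}$. Tensor identities are written in a unitary frame. For a $(1,0)$-form $\alpha$ set
$$
(\D\alpha)_{i\bar j}=\partial_{\bar j}\alpha_i+\partial_i\overline{\alpha_j}\,.
$$
Two pluriclosed metrics are in the same Aeppli class exactly when they differ by some $\D\alpha$. On pluriclosed metrics the flow has the two equivalent forms \cite{ST10}
\begin{equation}\label{flow}
\partial_tg=-S+Q=\D\xi\,,
\end{equation}
where $S_{i\bar j}=\Omega_{k\bar ki\bar j}$, $Q_{i\bar j}=T_{ik\bar p}\overline{T_{jk\bar p}}$ and, in holomorphic coordinates,
$$
\xi_i=g^{k\bar l}\partial_kg_{i\bar l}-\tfrac12\partial_i\log\det g\,.
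$$
The first form is strictly parabolic, so solutions depend smoothly on their initial data. We use two known facts.
\begin{enumerate}
\item[(F1)] If $\Theta\le4\rho^{-2}$ on $M\times[t-\rho^2/4,t]$, then $|\nabla^k\Omega|+|\nabla^{k+1}T|\le C_k\rho^{-k-2}$ on $M\times[t-\rho^2/8,t]$. A solution extends as long as $\Theta$ stays bounded. See \cite[Section 7]{ST11}.
\item[(F2)] A solution on $[0,t_*)$, $t_*<\infty$, with $g_t\ge c\,g_0$ for some $c>0$ extends past $t_*$. See \cite{S16,JS,GJS}; it is used in this form in \cite[Section 2]{FSV}.
\end{enumerate}

\section{Comparison of solutions in an Aeppli class}\label{sec3}

Let $g-\tilde g=\D\alpha_0$ and put
\begin{equation}\label{ell}
\ell=\max\Big\{\sup_M|\alpha_0|_g\,,\ \sup_M|\alpha_0|_{\tilde g}\Big\}\,.
\end{equation}
Let $g^s_t$ be the solution starting from $g^s=\tilde g+s\D\alpha_0$. Matrix inversion is convex, so $|\alpha_0|_{g^s}\le\ell$ for $s\in[0,1]$. Along a solution we consider the real-linear parabolic system
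\begin{equation}\label{lin}
\partial_t\alpha_i=\nabla_k\nabla_{\bar k}\alpha_i+T_{ik\bar p}\,\overline{\nabla_{\bar p}\alpha_k}\,.
\end{equation}

\begin{lemma}\label{linearization}
If $\alpha$ solves \eqref{lin} along $g^s_t$ with initial value $\alpha_0$, then $\partial_sg^s_t=\D\alpha$.
\end{lemma}

\begin{proof}
The variation of $\xi_i$ in a direction $h$ is $\nabla_kh_{i\bar k}-\frac12\partial_i\operatorname{tr}h$. Take $h=\D\alpha$ and put $u=\nabla_k\overline{\alpha_k}$, so that $\operatorname{tr}h=u+\bar u$. The Chern curvature has no $(2,0)$-part, hence $\nabla_k\nabla_i-\nabla_i\nabla_k=T_{ik\bar p}\nabla_p$. The variation is therefore
$$
\nabla_k\nabla_{\bar k}\alpha_i+T_{ik\bar p}\,\overline{\nabla_{\bar p}\alpha_k}+\tfrac12\partial_i(u-\bar u)\,.
$$
The operator $\D$ kills the last term, because $u-\bar u$ is imaginary.

The two expressions in \eqref{flow} agree on pluriclosed metrics, so their linearizations agree in pluriclosed directions. Thus $\D\alpha$ solves the linearization of $\partial_tg=-S+Q$. So does $\partial_sg_t^s$, with the same initial value, and uniqueness gives the claim.
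\end{proof}

Write $(\alpha\cdot T)_{k\bar p}=\overline{\alpha_i}\,T_{ik\bar p}$ and $(\nabla''\alpha)_{k\bar p}=\nabla_{\bar p}\alpha_k$.

\begin{lemma}\label{bochner}
Along a solution of the flow, let $\alpha$ solve \eqref{lin}, let $W$ be a real function with $\Box W=0$, and let $\gamma=\partial W$. Set
$$
a^2=|\nabla'\alpha|^2+|\nabla''\alpha-\alpha\cdot T|^2\,,\qquad b^2=|\nabla'\gamma|^2+|\nabla''\gamma+\gamma\cdot T|^2\,.
$$
Then
\begin{gather}
\Box|\alpha|^2=-a^2\,,\qquad\Box|\gamma|^2=-b^2\,,\label{b1}\\
\big|\partial|\alpha|^2\big|\le\sqrt2\,|\alpha|\,a\,,\qquad\big|\partial|\gamma|^2\big|\le\sqrt2\,|\gamma|\,b\,,\label{b2}\\
\big|\Box\re\ip\alpha\gamma+\ip{\D\alpha}{\nabla''\gamma}\big|\le ab\,.\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
Put $P=\partial_t-\nabla_k\nabla_{\bar k}$. We have $\nabla_{\bar k}\nabla_k\gamma_i=\nabla_k\nabla_{\bar k}\gamma_i+S_{i\bar p}\gamma_p$, and this curvature term cancels the one coming from $\partial_tg^{-1}$. Hence any two $(1,0)$-forms satisfy
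\begin{multline}\label{polar}
\Box\re\ip\alpha\gamma=\re\big(\ip{P\alpha}\gamma+\ip{P\gamma}\alpha-\ip{\nabla'\alpha}{\nabla'\gamma}\\
-\ip{\nabla''\alpha}{\nabla''\gamma}-\ip{\alpha\cdot T}{\gamma\cdot T}\big)\,.
\end{multline}
Equation \eqref{lin} says that $\ip{P\alpha}\beta=\ip{\beta\cdot T}{\nabla''\alpha}$ for every $\beta$. Differentiating $\Box W=0$ and using the commutation rule above gives $\ip{P\gamma}\beta=-\ip{\beta\cdot T}{\nabla''\gamma}$. Completing the squares in \eqref{polar} proves \eqref{b1}.

Next,
$$
\partial_k|\alpha|^2=\overline{\alpha_i}\,\nabla_k\alpha_i+\alpha_i\overline{\nabla_{\bar k}\alpha_i}\,,
$$
and $\alpha_i\overline{(\alpha\cdot T)_{i\bar k}}=0$ because $T$ is skew. The same holds for $\gamma$, and \eqref{b2} follows.

Finally, $\nabla''\gamma=(W_{k\bar p})$ is Hermitian, so $\ip{\D\alpha}{\nabla''\gamma}=2\re\ip{\nabla''\alpha}{\nabla''\gamma}$. Then \eqref{polar} becomes
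$$
\Box\re\ip\alpha\gamma+\ip{\D\alpha}{\nabla''\gamma}=\re\big(\ip{\nabla''\alpha-\alpha\cdot T}{\nabla''\gamma+\gamma\cdot T}-\ip{\nabla'\alpha}{\nabla'\gamma}\big)\,,
$$
which gives \eqref{b3}.
\end{proof}

By \eqref{b1} and the maximum principle, the form $\alpha$ of Lemma \ref{linearization} satisfies
\begin{equation}\label{contr}
|\alpha|_{g^s_t}\le\ell
\end{equation}
for as long as the solution exists, whatever its curvature.

\begin{prop}\label{compare}
Theorem \ref{mainA} holds under assumption {\rm(a)}.
\end{prop}

\begin{proof}
Let $h=\partial_sg^s_t=\D\alpha$. Suppose that, for some $s$, we have $\Theta\le4\rho^{-2}$ on $M\times[\tau-\rho^2/4,\tau]$. By (F1) and \eqref{contr}, the Bernstein estimates for the linear system \eqref{lin} give
\begin{equation}\label{bern}
|\nabla^kh|\le C_k\,\ell\,\rho^{-k-1}\qquad\mbox{at time }\tau\,.
\end{equation}
These estimates use only the maximum principle, so no injectivity radius bound is involved.

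Fix $t>0$ and let $r_s$ be the curvature scale of $g^s$ at time $t$. It is a Lipschitz function of $s$. Consider a value $s\in(0,1)$ at which it is differentiable. If $r_s=\sqrt t$, then $r_s$ is maximal and its derivative is zero. Otherwise the infimum defining $r_s$ is attained at some $(x,\tau)$. Put $\rho=\Theta(x,\tau)^{-1/2}$, so that $\rho<\sqrt t-\sqrt{t-\tau}\le\sqrt\tau$. By minimality, for $y\in M$ and $\tau'\in[\tau-\rho^2/4,\tau]$,
$$
\Theta(y,\tau')^{-1/2}\ge\rho+\sqrt{t-\tau}-\sqrt{t-\tau'}\ge\rho-\sqrt{\tau-\tau'}\ge\rho/2\,.
$$
Thus \eqref{bern} applies. The variation of the Chern connection is $\nabla'h$, so at $(x,\tau)$
$$
|\partial_s\Theta|\le C\big(|\nabla^2h|+|T||\nabla h|+\Theta|h|\big)\le C\ell\rho^{-3}\,.
$$
Hence $|\partial_s\Theta^{-1/2}|\le C\ell$ there. As a function of $s$, the quantity $\Theta(x,\tau)^{-1/2}+\sqrt{t-\tau}$ touches $r_s$ from above, so the two have the same derivative. We conclude that $|\partial_sr_s|\le C\ell$ almost everywhere. This proves the first estimate.

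If $\tilde r(t)\ge2C\ell$, then $r_s\ge\tilde r(t)/2$ for every $s$. By definition $\Theta\le4r_s^{-2}$ on $M\times[t-r_s^2/4,t]$. So \eqref{bern} holds at time $t$, for every $s$, with $\rho=\tilde r(t)/2$. The case $k=0$ shows that the metrics $g^s_t$ are uniformly equivalent. The difference of the Chern connections of $g^s_t$ and $\tilde g_t$ is the integral in $s$ of $\nabla'h$. Integrating \eqref{bern} in $s$ and arguing by induction on $k$ now gives the second estimate.

If $\tilde r(t)\ge c\sqrt t$, then $r(t)\ge c\sqrt t/2$ for large $t$, and \eqref{rate} follows.
\end{proof}

\section{Long-time existence along an Aeppli class}\label{sec4}

\begin{prop}\label{exist}
Suppose that the universal covering $\widetilde M$ has coordinates of exponential growth. Then the maximal existence time of the pluriclosed flow on $M$ depends only on the Aeppli class of the initial metric.
\end{prop}

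\begin{proof}
Keep the notation of Section \ref{sec3}, and let $\tilde g_t=g^0_t$ exist on $[0,t_1]$. Let $s_*$ be the supremum of those $s\le1$ for which $g^{s'}_t$ exists on $[0,t_1]$ for all $s'\le s$. We shall prove that
\begin{equation}\label{lower}
g^s_t\ge c\,\tilde g\qquad\mbox{for }s<s_*\,,\ t\le t_1\,,
\end{equation}
with $c>0$ independent of $s$. By continuous dependence and (F2), the solution $g^{s_*}_t$ then exists on $[0,t_1]$. Existence on $[0,t_1]$ is an open condition, so $s_*=1$. Exchanging $g$ and $\tilde g$ finishes the proof.

Choose a compact set $B\subset\widetilde M$ which projects onto $M$. Choose holomorphic functions $f_1,\dots,f_N$ of exponential growth whose differentials span the cotangent spaces along $B$. Let $d$ be a smooth function on $\widetilde M$ which differs from the distance to a fixed point by a bounded amount and has bounded derivatives of every positive order. By the Cauchy estimates there is $\kappa$ such that $W_0=e^{\kappa d}$ satisfies $\sum|df_j|^2_{g^s}\le CW_0$ for all $s$. Fix $\lambda$ with $|\partial W_0|_{g^s}\le\lambda W_0$ for all $s$.

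For $s<s_*$ let $W=W^s$ solve $\Box W=0$ along the lift of $g^s_t$, with initial value $W_0$ and with $W/W_0$ bounded. The function $W/W_0$ solves a uniformly parabolic equation with bounded smooth coefficients. Hence, for each fixed $s$, it is bounded away from zero and has bounded derivatives in $x,t,s$. This justifies the maximum principle on $\widetilde M\times[0,t_1]$ in what follows.

Since $\Box\re f_j=0$, formula \eqref{b1} gives $\Box|df_j|^2\le0$. Therefore
\begin{equation}\label{dfW}
\sum|df_j|^2_{g^s_t}\le CW^s\,.
\end{equation}
It remains to bound $W^s$ on $B$, uniformly in $s$.

Let $\gamma,a,b$ be as in Lemma \ref{bochner}. As in Hamilton's gradient estimate \cite{Ham}, formulas \eqref{b1} and \eqref{b2} give
\begin{align*}
\Box\frac{|\gamma|^2}W&=-\frac{b^2}W+\frac{2\re\ip{\partial|\gamma|^2}\gamma}{W^2}-\frac{2|\gamma|^4}{W^3}\le-\frac1W\Big(b-\frac{\sqrt2\,|\gamma|^2}W\Big)^2.
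\end{align*}
Thus $|\gamma|^2/W\le\lambda^2W$, and consequently
$$
\Box\frac{|\gamma|^2}W\le-\frac{b^2}{2W}+2\lambda^4W\,.
$$
Using also \eqref{contr},
$$
\Box(|\alpha|^2W)=-a^2W-2\re\ip{\partial|\alpha|^2}\gamma\le-\tfrac12a^2W+4\ell^2\lambda^2W\,.
$$
By Lemma \ref{linearization}, the function $V=\partial_sW$ satisfies $\Box V=-\ip{\D\alpha}{\nabla''\gamma}$ and vanishes at $t=0$. So \eqref{b3} gives $\Box(V-\re\ip\alpha\gamma)\le ab$. Since $ab\le\frac12a^2W+\frac12b^2/W$, the function
$$
E=V-\re\ip\alpha\gamma+|\alpha|^2W+|\gamma|^2/W
$$
satisfies $\Box E\le CW$, with $E\le CW$ at $t=0$ and $C=C(\ell,\lambda)$. Hence $E\le C(1+t)W$. Since $|\ip\alpha\gamma|\le\ell\lambda W$, we obtain
$$
\partial_s\log W^s\le C(1+t)\,.
$$
Therefore $W^s\le e^{C(1+t_1)}W^0$, where $W^0$ is the solution for $s=0$. Together with \eqref{dfW} on $B$, this proves \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
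By Proposition \ref{exist}, (c) implies (a). On a K\"ahler manifold the maximal existence time is determined by the Aeppli class \cite[Theorem 1.1]{S26}, so (b) implies (a). Proposition \ref{compare} concludes the proof.
\end{proof}

\section{The left-invariant pluriclosed flow on infra-solvmanifolds}\label{sec5}

In this section $M=\Gamma\backslash G$ is a complex infra-solvmanifold and $g_t$ is a left-invariant solution. Let $H=d^c\omega$, let $R$ be the Riemannian scalar curvature, and let $\mu$ be the bracket of $\g$. We include a proof of the following estimates; see \cite{FLS1,FLS2} for the general theory.

\begin{prop}\label{homIII}
The solution $g_t$ is immortal and of Type III. If $G$ is completely solvable, then $|\mu|^2_{g_t}\le C/(1+t)$.
\end{prop}

\begin{proof}
Up to diffeomorphisms and a constant change of time, $(g_t,H_t)$ is a generalized Ricci flow \cite{ST13}. All the scalar quantities below are constant in space. Since $G$ is solvable, $R\le0$ \cite[Theorem 3.1]{Mil}, so $\sigma=\frac1{12}|H|^2-R\geq0$. The monotonicity formula for the generalized $\mathcal F$-functional \cite[Chapter 6]{GS}, applied with a spatially constant weight, gives
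$$
-\sigma'\ge c\,|\Ric-\tfrac14H^2|^2\ge c'\,(R-\tfrac14|H|^2)^2\ge c'\sigma^2\,.
$$
Let $[0,t_*)$ be the maximal interval. It follows that $\sigma\le C/(1+t)$ and that
$$
\int_t^{t_*}\big(|\Ric|^2+|H|^4\big)\le C\sigma(t)\,.
$$
The gap theorem of B\"ohm, Lafuente and Simon \cite{BLS} states that $|\Rm|\le C(n)|\Ric|$ on homogeneous manifolds. Moreover, the equation $\partial_tH=\Delta_dH$ gives
$$
\partial_t|H|^2\le-c\,|\nabla^gH|^2+C(|\Rm|^2+|H|^4)\,,
$$
where $\nabla^g$ is the Levi-Civita connection. Since $\Theta\le C(|\Rm|+|\nabla^gH|+|H|^2)$, we get
\begin{equation}\label{L2}
\int_t^{t_*}\Theta^2\le\frac C{1+t}\,.
\end{equation}

Suppose that $t\Theta(t)=\max_{\tau\le t}\tau\Theta(\tau)\geq 4$. Then $\Theta\le2\Theta(t)$ on $[t/2,t]$. By (F1), $|\partial_t\Theta|\le C\Theta(t)^2$ on an interval of length $c/\Theta(t)$ ending at $t$. After decreasing $c$, we have $\Theta\ge\Theta(t)/2$ on this interval, and \eqref{L2} yields $t\Theta(t)\le C$. So $t\Theta$ is bounded, and $t_*=\infty$ by (F1).

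If $G$ is completely solvable, its Killing form $\mathcal B$ is positive semidefinite. Since $G$ is unimodular, $R=-\frac14|\mu|^2-\frac12\operatorname{tr}_g\mathcal B$ \cite[Chapter 7]{Besse}. Hence $|\mu|^2\le4\sigma$.
\end{proof}

\begin{lemma}\label{limit}
Let $G$ be completely solvable. There are $t_j\to\infty$ such that $g_j=g_{t_j}/t_j$ converges to a positive semidefinite form $g_\infty$ on $\g$. Its kernel $\f f$ is an ideal invariant under $J$ and $K$. On $\f s=\g/\f f$ there is a linear form $A$ with
\begin{equation}\label{tame}
A([JX,X])>0\qquad\mbox{for all }X\in\f s\setminus\{0\}\,.
\end{equation}
\end{lemma}

\begin{proof}
Consider the Bismut connection form of the canonical bundle in a left-invariant unitary frame. It gives $\partial_t\omega_t=(d\vartheta_t)^{1,1}$, where $\vartheta_t\in\g^*$ satisfies
$$
|\vartheta_t|_{g_t}\le C|\mu|_{g_t}\le C(1+t)^{-1/2}\,.
$$
For $m=\operatorname{tr}_{g_0}g_t$ we get $m'\le C|\vartheta_t|_{g_0}\le C\sqrt{m/(1+t)}$. Hence $m\le C(1+t)$, and $|\vartheta_t|_{g_0}$ is bounded. Choose $t_j$ so that $g_j\to g_\infty$ and $t_j^{-1}\int_0^{t_j}\vartheta_\tau\,d\tau\to A$. Then
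$$
g_\infty(X,X)=dA(X,JX)=A([JX,X])\,.
$$
The bound $|[X,X']|_{g_j}\le C|X|_{g_j}|X'|_{g_j}$ shows that $\f f$ is an ideal. It is invariant under $J$ and $K$ because $g_\infty$ is.

It remains to see that $A$ vanishes on $\f f$. Since $|\partial_tg|\le C/(1+t)$, we have $g_\tau\le C_\epsilon\,g_{t_j}$ for $\tau\in[\epsilon t_j,t_j]$. Splitting the integral at $\epsilon t_j$ gives
$$
\Big|\frac1{t_j}\int_0^{t_j}\vartheta_\tau(X)\,d\tau\Big|\le C\epsilon|X|_{g_0}+C_\epsilon|X|_{g_j}\,.
$$
For $X\in\f f$, let $j\to\infty$ and then $\epsilon\to0$.
\end{proof}

The next lemma adapts Pyatetskii-Shapiro's argument for normal $j$-algebras \cite{PS}. We do not assume that $dA$ has type $(1,1)$.

\begin{lemma}\label{jalg}
Let $\f s$ be a completely solvable Lie algebra with an integrable complex structure $J$ and a linear form $A$ satisfying \eqref{tame}. Then:
\begin{enumerate}
\item[(i)] $[\f s,\f s]$ is the nilradical of $\f s$;
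\item[(ii)] $\f s=[\f s,\f s]+J[\f s,\f s]$;
\item[(iii)] every unimodular quotient of $\f s$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on the dimension, the case $\f s=0$ being trivial. Let $\R X$ be a one-dimensional ideal, and write $[Z,X]=\chi(Z)X$. By \eqref{tame}, $\chi(JX)\ne0$. Normalize $X$ so that $E=JX$ satisfies $\chi(E)=1$. The subspace
$$
\f p=\{Z:\chi(Z)=\chi(JZ)=0\}
$$
is a $J$-invariant complement of $\R X\oplus\R E$. Integrability gives
$$
[E,JZ]-J[E,Z]=-\chi(Z)X-\chi(JZ)E\,.
$$
Since $\chi$ kills commutators, $\ad E$ preserves $\f p$ and commutes with $J$ on it.

Let $\f s_c$ and $\f p_c$ be the generalized eigenspaces of $\ad E$. Suppose that its least eigenvalue $c$ is negative. A non-zero $Z\in\f p_c$ then has $[JZ,Z]\in\f s_{2c}=0$, contradicting \eqref{tame}. Thus
$$
\f s=\f s_+\oplus\R E\oplus\f p_0\,,\qquad\f s_+=\bigoplus_{c>0}\f s_c\subset[\f s,\f s]\,.
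$$
Here $\f p_0=\f s_0\cap\ker\chi$ is a $J$-invariant subalgebra, and the inductive hypothesis applies to it. This gives (ii), since $E=JX$ and $X\in\f s_+$.

The nilradical of $\f s$ contains $\f s_+$ and lies in $\ker\chi=\f s_+\oplus\f p_0$. It meets $\f p_0$ in a nilpotent ideal of $\f p_0$, which is contained in $[\f p_0,\f p_0]$. This gives (i).

In a unimodular quotient $\ad E$ has trace zero, so $\f s_+$ maps to zero. The image of $\f p_0$ is then an ideal, so it is unimodular and hence abelian. A derivation of a solvable Lie algebra takes values in its nilradical. Therefore $[E,\f p_0]\subset[\f p_0,\f p_0]$ also maps to zero, which gives (iii).
\end{proof}

\section{Proof of the main result on infra-solvmanifolds}\label{sec6}

We first verify condition (c), using the classical holomorphic map of $G$ into a complex homogeneous space (see \cite{Snow}).

\begin{lemma}\label{coord}
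A simply connected solvable Lie group with a left-invariant complex structure has coordinates of exponential growth.
\end{lemma}

\begin{proof}
Let $G_\C$ be the simply connected group with Lie algebra $\g_\C$. Let $G^{0,1}$ and $N$ be its analytic subgroups with Lie algebras $\g^{0,1}$ and $\f n=[\g_\C,\g_\C]$. Both are closed and simply connected. The group $N'=N\cap G^{0,1}$ is connected, because $G^{0,1}/N'$ is a vector group. The natural map $G\to G_\C/G^{0,1}$ is a local biholomorphism.

Choose a basis $e_1,\dots,e_m$ of $\g_\C$ modulo $\f n$ such that $e_{q+1},\dots,e_m$ lie in $\g^{0,1}$ and span it modulo $\f n$. Each $x\in G_\C$ is uniquely written as
$$
x=\exp(z_1e_1)\cdots\exp(z_qe_q)\cdot\nu\cdot\exp(z_{q+1}e_{q+1})\cdots\exp(z_me_m)\,,\qquad\nu\in N\,,
$$
where the $z_i$ are linear coordinates on $G_\C/N$. The functions $z_1,\dots,z_q$ and the coset $\nu N'$ identify $G_\C/G^{0,1}$ with $\C^q\times N/N'$. Since $N$ is nilpotent, $N/N'$ has global coordinates which are polynomials in $\log\nu$.

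Let $x\in G$ be at distance $d$ from the identity. Then $|z_i|\le Cd$, so $\nu$ is at distance at most $Cd$ from the identity in $G_\C$. In a faithful representation of $\g_\C$ the element $\nu$ is unipotent and has norm at most $Ce^{Cd}$. Hence $|\log\nu|\le Ce^{Cd}$, and all the coordinates have exponential growth.
\end{proof}

The following statement is of the type proved by Console and Fino \cite{CF} for many nilmanifolds. Without the pluriclosed hypothesis it is false, as the completely solvable Nakamura manifold shows \cite{AK}.

\begin{prop}\label{cohom}
Let $M=\Gamma\backslash G$ be a complex infra-solvmanifold with $G$ completely solvable, and suppose that $M$ admits a pluriclosed metric. Then symmetrization induces the identity on the Dolbeault and Aeppli cohomology of $M$.
\end{prop}

\begin{proof}
By symmetrization $M$ has a left-invariant pluriclosed metric. Let $g_j$ and $\f f$ be given by Lemma \ref{limit}, and let $F\subset G$ be the analytic subgroup with Lie algebra $\f f$. It is normal in $L$. We show that for large $j$ every $\bar\partial$-harmonic form of $g_j$ is left-invariant. Forms are viewed as maps on $Y$, as in Section \ref{sec2}.

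\smallskip
\emph{Step 1: for large $j$, harmonic forms are $F$-invariant.} Let $\Pi$ be the orthogonal projection of $L^2(Y)$ onto the $F$-invariant functions. It commutes with $L$, so it preserves smooth functions and harmonic forms. If the claim fails, then along a subsequence there are $g_j$-harmonic forms $\varphi_j$ with $\|\varphi_j\|=1$ and $\Pi\varphi_j=0$.

In a $g_j$-orthonormal basis $\{e_i\}$, the Dolbeault Laplacian is $-\frac12\sum e_i^2$ plus lower order terms with constant coefficients. These are bounded uniformly in $j$, because $|\mu|_{g_j}\le C$. Integration by parts gives
$$
\|X\varphi_j\|\le C|X|_{g_j}\qquad\mbox{for }X\in\g\,.
$$
By equivariance, the derivative of $\varphi_j$ along an element of the Lie algebra of $K$ is given by a fixed endomorphism of $\Lambda^*\g^*_\C$. This endomorphism is skew for every $g_j$, so its norm does not depend on $j$.

Since $g_j$ is bounded, the components of $\varphi_j$ in an orthonormal basis are bounded in $W^{1,2}(Y)$. A subsequence converges in $L^2$ to some $u\ne0$ with $\Pi u=0$. But $|X|_{g_j}\to0$ for $X\in\f f$, so $u$ is $F$-invariant. This is a contradiction.

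\smallskip
\emph{Step 2: smooth $F$-invariant functions on $Y$ are killed by $[\g,\g]$.} These functions live on the compact homogeneous space $Z=\overline{\Gamma F}\backslash L$. It carries an $L$-invariant measure, hence an invariant smooth density. Let $\f l$ be the Lie algebra of $L$. Pulling the density back by the surjection $\f l\to T_zZ$ gives a decomposable form $\pm\nu_z\in\Lambda^{\dim Z}\f l^*$. Its kernel is the isotropy algebra $\f l_z$, which contains $\f f$.

For $X\in\g$, the form $(e^{t\ad X})^*\nu_z$ is again one of the forms $\pm\nu_{z'}$, so it is bounded for $t\in\R$. As $\ad X$ has real eigenvalues on $\f l$, this forces $(\ad X)^*\nu_z=0$. Therefore $\ad X$ preserves $\f l_z$ and has trace zero on $\f l/\f l_z$. Since $\ad X$ takes values in $\g$, it follows that $\g/(\g\cap\f l_z)$ is a unimodular quotient of $\f s$. By Lemma \ref{jalg}(iii) it is abelian. Thus $[\g,\g]\subset\f l_z$ for every $z$.

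\smallskip
\emph{Step 3: $F$-invariant harmonic forms are constant.} We work in the complex $C^\infty(Z)\otimes\Lambda^{p,*}\g^*$, without imposing $K$-equivariance. Let $X\in[\g,\g]$ and $U=X+\sqrt{-1}JX\in\g^{0,1}$. By Step 2, Cartan's formula reads
$$
\bar\partial\iota_U+\iota_U\bar\partial=\mathcal R+\mathcal N\,.
$$
Here $\mathcal R=\sqrt{-1}JX$ acts on the coefficients, and $\mathcal N$ is the constant endomorphism of $\Lambda^{p,q}\g^*$ induced by $\ad U$.

The operator $\mathcal R$ is symmetric. It commutes with $\mathcal N$, $\bar\partial$ and $\bar\partial^*$, because $\g$ acts on $C^\infty(Z)$ by commuting vector fields. Hence $\mathcal N$ also commutes with $\bar\partial$. The roots of $\g$ are real and vanish on $X$, so the eigenvalues of $\mathcal N$ are purely imaginary.

Let $\pi$ be the characteristic polynomial of $-\mathcal N$ on $\Lambda^{p,q}\g^*$. Then $\pi(\mathcal R)=\pi(\mathcal R)-\pi(-\mathcal N)$ is $\mathcal R+\mathcal N$ times a polynomial in $\mathcal R$ and $\mathcal N$. If $\varphi$ is a harmonic $(p,q)$-form, then $\pi(\mathcal R)\varphi$ is both $\bar\partial$-exact and harmonic, so it vanishes. Since $\mathcal R$ is symmetric and the only possible real root of $\pi$ is zero, $\mathcal R\varphi=0$.

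Thus $\varphi$ is killed by $\f f+[\g,\g]+J[\g,\g]$, which equals $\g$ by Lemma \ref{jalg}(ii). So $\varphi$ is constant on $Y$.

\smallskip
This proves the assertion for Dolbeault cohomology. The kernel of symmetrization is therefore a bounded double complex with zero $\bar\partial$-cohomology and, by conjugation, zero $\partial$-cohomology. Such a complex has zero Aeppli cohomology \cite{Ste}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
The solution $\tilde\omega_t$ is immortal and of Type III by Proposition \ref{homIII}, and (c) holds by Lemma \ref{coord}. Part 1 follows from Theorem \ref{mainA}.

Let $G$ be completely solvable. By Proposition \ref{cohom}, the symmetrization $\tilde\omega$ of $\omega$ lies in $[\omega]_A$, so part 1 applies. By \eqref{rate}, every derivative of $(\omega_t-\tilde\omega_t)/t$ is $O(t^{-1/2})$ with respect to $\tilde g_t/t$. Hence the two rescaled families have the same pointed limits on $G$.

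If $G$ is abelian, the limit is flat $\C^n$. Otherwise $\tilde g_t$ is not flat, and we use the theorem of \cite{FLS2}: on a simply connected group with positive semidefinite Killing form, the rescalings $\tilde g_{t_j}/t_j$ of a non-flat invariant solution subconverge to an invariant expanding pluriclosed soliton. By homogeneity the base points play no role.
\end{proof}

\section{Applications to Oeljeklaus-Toma and K\"ahler manifolds}\label{sec7}

\begin{cor}
Let $\omega$ be any pluriclosed metric on an Oeljeklaus-Toma manifold $M$ covered by $\mathbb H^s\times\C^s$. Then $\omega_t$ is of Type III, and $(M,\frac{\omega_t}{1+t})$ converges in the Gromov-Hausdorff sense to the flat torus $(\mathbb T^s,d)$ of \cite[Theorem 1.1]{FV}. On the universal covering it converges in the Cheeger-Gromov sense to an expanding algebraic soliton.
\end{cor}

\begin{proof}
Let $G$ be the group of transformations
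$$
(z_i,w_i)\mapsto(\lambda_iz_i+x_i,\ \lambda_i^{-1/2}w_i+v_i)\,,\qquad\lambda_i>0\,,\ x_i\in\R\,,\ v_i\in\C\,.
$$
It is completely solvable and acts simply transitively on $\mathbb H^s\times\C^s$. By the criterion for the existence of pluriclosed metrics recalled in \cite[Theorem 5.1]{FV}, the deck group lies in $G\ltimes{\rm U}(1)^s$. So Theorem \ref{mainB} applies, and $[\omega]_A$ contains a $G$-invariant metric.

Put $\omega^i=dz_i/\operatorname{Im}z_i$ and $\gamma^i=(\operatorname{Im}z_i)^{1/2}dw_i$. We use the Lie algebra computation of \cite[Proposition 5.2]{FV}, with the constants $c_{ki}$ there equal to zero. It shows that this metric is diagonal in the coframe $\{\omega^i,\gamma^i\}$, up to terms $C_i\,\omega^i\wedge\bar\gamma^i$ and their conjugates. If $C_i\ne0$, then $\gamma^i$ descends to $M$, and $\omega^i\wedge\bar\gamma^i=4\sqrt{-1}\,\partial\bar\gamma^i$. Hence $[\omega]_A$ contains a diagonal metric $\tilde\omega$. The convergence statements hold for $\tilde\omega_t$ by \cite[Theorem 1.1]{FV}, and they pass to $\omega_t$ by \eqref{rate}.
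\end{proof}

\begin{cor}
Let $M$ be a compact K\"ahler manifold with nef canonical bundle. Then either every solution of the pluriclosed flow on $M$ is of Type III, or none is. In the first case every solution is asymptotic to a K\"ahler-Ricci flow, in the sense of \eqref{rate}.
\end{cor}

\begin{proof}
The Aeppli class of a pluriclosed metric contains a K\"ahler metric \cite[Lemma 2.1]{S26}, whose flow is an immortal K\"ahler-Ricci flow. By Theorem \ref{mainA}, one of the two solutions is of Type III exactly when the other is, and then \eqref{rate} holds. For the K\"ahler-Ricci flow this property does not depend on the initial metric \cite{WZ}.
\end{proof}

\end{document}
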